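# The Space Complexity of Quantiles with Deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the memory needed to approximate ranks and quantiles in a stream with insertions and deletions. For a universe of size $U$ and additive error $\varepsilon$, the best known bounds were $\Omega(\varepsilon^{-1}\log U)$ and $O(\varepsilon^{-1}\log^{3/2}U)$ words. We prove that every one-pass algorithm needs $\Omega(\varepsilon^{-1}\log^{3/2}U)$ words when $U^{-0.9}\le\varepsilon\le 1/\sqrt{\log U}$, even to find an approximate median of a polynomially long stream. Hence the dyadic CountSketch is optimal. We also give matching upper and lower bounds for larger $\varepsilon$, for failure probabilities down to $U^{-10}$, and for answering all rank queries simultaneously.

## 1. Introduction

A *strict turnstile stream* is a sequence of at most $n$ updates $x_i\leftarrow x_i\pm1$ to a vector $x\in\mathbb Z^U$ that starts at zero and stays nonnegative. For the final vector, put $N=\|x\|_1\ge1$ and $R_x(t)=\sum_{i\le t}x_i$. Each of the following tasks must be solved with probability at least $1-\delta$, for every fixed stream and query.

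- **Rank.** Given $t$ after the stream, estimate $R_x(t)$ within $\varepsilon N$.
- **Quantile.** Given $\phi\in(0,1)$ after the stream, output $m$ with $R_x(m)\ge(\phi-\varepsilon)N$ and $R_x(m-1)\le(\phi+\varepsilon)N$.
- **Median.** The case $\phi=1/2$ of Quantile.
- **AllRanks.** Estimate $R_x(t)$ within $\varepsilon N$ for all $t$ simultaneously.

A randomized algorithm is a distribution over deterministic one-pass algorithms. Its *space* is the number of bits it retains between updates. Time and random bits are free, which strengthens the lower bounds. A *word* has $O(\log(nU))$ bits. We write $\log=\log_2$ and $\log_+=\max(0,\log)$.

### Previous results

Without deletions, $O(1/\varepsilon)$ words suffice [GSW24]. The problem with deletions goes back to Gilbert, Kotidis, Muthukrishnan and Strauss [GKMS02]. Their bound was improved by Cormode and Muthukrishnan [CM05], and then by the dyadic CountSketch of Luo, Wang, Yi and Cormode [LWYC16], which uses $O(\varepsilon^{-1}\log^{3/2}U\,\log^{3/2}(\varepsilon^{-1}\log U))$ words.

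The best known bounds are due to Bulánek, Kumar, Meka, Nelson and Sarlós [BKMNS26]. For Rank they prove an upper bound of
$$O\big(\varepsilon^{-1}\log^{3/2}U\,\log(1/\delta)\big)\text{ words}$$
and a lower bound of $\Omega(\varepsilon^{-1}\log U)$ words, leaving a gap of $\sqrt{\log U}$. They also show that algorithms based on factorizing the prefix-sum matrix cannot improve on $\log^{3/2}U$ by more than $\log\log U$ factors; see also [LMW26]. These factorization bounds do not apply to general algorithms. For large $\varepsilon$, a standard alternative is to draw $O(\varepsilon^{-2}\log(1/\delta))$ samples with an $\ell_1$-sampler [JW18].

### The new result

Define
$$K(L)=\min\left\{\frac{L}{\varepsilon^2},\ \frac{\sqrt{L\log U}}{\varepsilon}\right\}.$$

**Theorem 1.** *There are absolute constants $\varepsilon_0>0$ and $U_0$ such that the following holds whenever $U\ge U_0$, $n\ge U^4$, $U^{-0.9}\le\varepsilon\le\varepsilon_0$ and $U^{-10}\le\delta\le1/3$.*

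1. *The space complexity of each of Rank, Quantile and Median is*
$$\Theta\Big(K\big(\log\tfrac1\delta\big)\,\log U\,\log n\Big)\text{ bits.}$$
2. *The space complexity of AllRanks is*
$$\Theta\Big(K\big(\log\tfrac1\delta+\log_+\tfrac1{\varepsilon^2\log U}\big)\,\log U\,\log n\Big)\text{ bits.}$$

*The lower bounds hold for all algorithms. The upper bounds are attained by linear sketches.*

For $\varepsilon\le1/\sqrt{\log U}$, part 1 gives
$$\Theta\big(\varepsilon^{-1}\log^{3/2}U\sqrt{\log(1/\delta)}\big)\text{ words.}$$
This closes the gap in [BKMNS26] and improves their dependence on $\delta$ to the optimal one. For $\varepsilon\le1/\log U$ and constant $\delta$, AllRanks takes $\Theta(\varepsilon^{-1}\log^{3/2}U\sqrt{\log(1/\varepsilon)})$ words. For $\varepsilon\ge\sqrt{\log(1/\delta)/\log U}$, sampling is optimal.

The lower bound is the main contribution. For streams shorter than $U^4$, it can be applied to a sub-universe of size $\lfloor n^{1/4}\rfloor$. Our upper bounds concern space only: one decoder uses exhaustive search. For Rank with constant $\delta$ and $\varepsilon\le1/\sqrt{\log U}$, the efficient algorithm of [BKMNS26] already matches our lower bound.

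### Method

Megow, Stein and Verschae [MSV26] study summaries of distributions for binary search. They judge a summary by how well it locates point masses. Their central estimate is that a bounded polynomial has small increments, and their bit lower bound counts the entropy of one random atom per block.

Our lower bound has two analogous ingredients. Here the bounded object is the error of an arbitrary algorithm. Its increments are taken down a tree of depth $h\asymp\log U$, and a martingale inequality controls them.

The consequence is that rank estimates with error $c\sqrt h$ suffice to locate an atom of mass only $1$. A decoder inserts decoy atoms at all scales around a query point. The unknown atom plays the role of one decoy, and the algorithm cannot tell which. An error of size $c\sqrt h$ is spread over $h$ martingale steps, so at most steps it changes by much less than $1$. Such a step exposes a digit of the unknown position. An algorithm with relative error $\varepsilon$ must therefore remember $\Omega(h)$ bits about each of $\Omega(\sqrt h/\varepsilon)$ atoms.

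We also use geometrically weighted copies of the instance, as in [DIPW10, BKMNS26]. A random mask makes the algorithm depend only on the final vector, in the spirit of [LNW14]. Errors accumulating down a tree also appear in the privacy lower bound of [BL26]. Our upper bound refines the dyadic Johnson–Lindenstrauss sketch of [MSV26].

## 2. Locating a unit atom from coarse rank comparisons

Consider the leaves $\{1,\dots,64\}^h$ of a 64-ary tree, in lexicographic order. For a leaf $t$, write $t_j$ for its $j$-th digit, $t_{<j}$ for the preceding digits, and $e_t$ for a unit mass at $t$. Fix $J\subseteq[h]$ with $|J|=g\ge1$.

A *$J$-probe* is a random pair $(w,t)$. The leaf $t$ is uniform. Given $t$, for each $j\in J$ independently, the leaf $y^j$ is uniform subject to $y^j_{<j}=t_{<j}$. Finally $w=\sum_{j\in J}e_{y^j}$.

An *oracle* is any function $f(w,t,u)\in\{0,1\}$ of a multiset $w$ of $g$ leaves, a leaf $t$ and an integer $u$. Fix an integer $\sigma\ge1$. Call $(w,t)$ *bad* unless
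$$f(w,t,R_w(t)-\sigma)=1\quad\text{and}\quad f(w,t,R_w(t)+\sigma)=0.$$
Let $\eta(f)$ be the probability that a $J$-probe is bad.

**Lemma 2.** *Let $0<\lambda\le1$. There is a randomized procedure that receives $j\in J$, the prefix $X_{<j}$ of an unknown leaf $X$, and black-box access to*
$$(w',t,u)\mapsto f(w'+e_X,t,u),$$
*and outputs a list of at most four digits. For every oracle $f$, if $j\in J$ and $X$ are independent and uniform, the list misses $X_j$ with probability at most*
$$64\left(\frac{600\,\sigma}{\lambda g}+40\,e^{2\lambda\sigma}\eta(f)\right).$$

*Proof.* **A score.** Put $\beta=e^\lambda$. For an integer $\rho$, define
$$Z(w,t,\rho)=\beta^{-\sigma}+\sum_{u=-\sigma+1}^{\sigma}(\beta^u-\beta^{u-1})\,f(w,t,\rho+u)\ \in[\beta^{-\sigma},\beta^{\sigma}].$$
Shifting the summation index gives
$$\beta Z(w,t,\rho)-Z(w,t,\rho-1)=(\beta-1)\big[\beta^{-\sigma}(1-f(w,t,\rho-\sigma))+\beta^\sigma f(w,t,\rho+\sigma)\big].$$
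Hence
$$0\le\beta Z(w,t,R_w(t))-Z(w,t,R_w(t)-1)\le2(\beta-1)\beta^\sigma\,\mathbf 1[(w,t)\text{ is bad}].\tag{1}$$

**Small increments.** Generate a probe in $h$ steps. At step $j$, first draw $y^j$ uniformly below $t_{<j}$ if $j\in J$, and then draw $t_j$ uniformly and independently. Let $\mathcal F_j$ be the history through step $j$. Set
$$W_j=\mathbb E[Z(w,t,R_w(t))\mid\mathcal F_j],\qquad d_j=\ln(W_j/W_{j-1}).$$
Since $W_j$ is a martingale, $\mathbb E e^{d_j}=1$. Therefore
$$\sum_{j=1}^h\mathbb E\big[e^{d_j}-1-d_j\big]=\ln W_0-\mathbb E\ln W_h\le2\lambda\sigma .$$
The function $e^d-1-d$ is nonnegative, and is at least $\lambda^2/300$ when $|d|\ge\lambda/10$. Thus
$$\sum_{j=1}^h\Pr[|d_j|>\lambda/10]\le600\,\sigma/\lambda .$$

Call a history through step $j$ *calm* if
$$|d_j|\le\lambda/10\quad\text{and}\quad\Pr[(w,t)\text{ is bad}\mid\mathcal F_j]\le\beta^{-2\sigma}/40 .$$
By the previous bound and Markov's inequality, for uniform $j\in J$ the history fails to be calm with probability at most
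$$\kappa=\frac{600\,\sigma}{\lambda g}+40\beta^{2\sigma}\eta(f).$$
Now stop just before $t_j$ is drawn. With probability at least $1-64\kappa$, all 64 values of $t_j$ lead to calm histories.

**The procedure.** Set $t_{<j}=X_{<j}$, and sample $y^i$ for $i\in J$, $i<j$, as in a probe. Regard the unknown leaf $X$ as $y^j$. This partial history has exactly the law of a probe stopped just before $t_j$ is drawn.

Let $w'=\sum_{i\in J\setminus\{j\}}e_{y^i}$. For each digit $a$, set $t_j=a$ and compute
$$O_a=\mathbb E\big[Z(w'+e_X,\,t,\,R_{w'}(t))\big],$$
where the expectation is over steps $j+1,\dots,h$. The law of these steps depends only on $X_{<j}$ and $a$, so $O_a$ can be computed exactly from the black box.

Let $\hat a$ be the first digit with $\ln O_{\hat a}>\ln O_1+\lambda/2$. Output $\{1,64,\hat a-1,\hat a\}$, or $\{1,64\}$ if there is no such digit.

**Correctness.** Suppose all 64 histories are calm. Let $W_j(a)$ be the value of $W_j$ when $t_j=a$, and write $w=w'+e_X$.

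If $a<X_j$, then $R_{w'}(t)=R_w(t)$, so $O_a=W_j(a)$. If $a>X_j$, then $R_{w'}(t)=R_w(t)-1$, and (1) gives
$$0\le\beta W_j(a)-O_a\le\frac{(\beta-1)\beta^{-\sigma}}{20}\le\frac{\lambda}{20}\,\beta W_j(a).$$
In this case $|\ln O_a-\ln W_j(a)-\lambda|\le\lambda/10$. Using $|d_j|\le\lambda/10$, we obtain
$$\big|\ln O_a-\ln W_{j-1}-\lambda\,\mathbf 1[a>X_j]\big|\le\lambda/5\qquad\text{for all }a\ne X_j .$$
If $1<X_j<64$, this forces $\hat a\in\{X_j,X_j+1\}$. The digits $1$ and $64$ are always listed. So the list contains $X_j$. ∎

## 3. The lower bound

### 3.1 Reduction to comparisons

An *$\varepsilon$-comparison algorithm* processes a stream of length at most $n/2$. It then receives $N$, a point $t\in[U-1]$ and an integer $\theta$. It must answer $1$ if $\theta<R_x(t)-\varepsilon N$, and $0$ if $\theta>R_x(t)+\varepsilon N$. Otherwise either answer is correct.

Its *error* is the worst-case probability of answering a fixed query incorrectly. Its *uniform error* is the worst-case probability of answering some query incorrectly. A majority vote of $O(1)$ copies reduces either error from $1/3$ to any positive constant.

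Rank gives a comparison algorithm with error $\delta$, and AllRanks gives one with uniform error $\delta$.

Median, and hence Quantile, gives a $2\varepsilon$-comparison algorithm with error $\delta$. Queries with $\theta\notin[0,N]$ are trivial. Otherwise append $N-\theta$ insertions of $1$ and $\theta$ insertions of $U$. The total mass becomes $2N$, and the rank of $t$ becomes $R_x(t)+N-\theta$. Let $m$ be an approximate median. If $m\le t$, then $\theta\le R_x(t)+2\varepsilon N$. If $m>t$, then $\theta\ge R_x(t)-2\varepsilon N$. So $\mathbf 1[m\le t]$ is a correct answer.

It therefore suffices to treat comparison algorithms. Throughout this section, $U$ is large, $n\ge U^4$, $U^{-0.9}\le\varepsilon\le10^{-7}$, and
$$c=10^{-3},\qquad h=\lfloor(\log U)/100\rfloor,\qquad r=\lfloor(\log n)/4\rfloor .$$

**Proposition 3.** *Let $L\ge30$, and consider an $\varepsilon$-comparison algorithm with space $S$. Assume one of the following.*

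*(a) Its error is at most $e^{-L}$. In this case put $q=1$.*

*(b) Its uniform error is at most $1/16$. In this case put $q=\lceil2e^L\rceil$.*

*If an integer $g$ satisfies*
$$\frac L{c^2}\le g\le\min\left\{h,\ \frac{c^2L}{(6q\varepsilon)^2}\right\},\tag{2}$$
*then $S\ge rkh-2$, where $k=\lfloor c\sqrt{Lg}/(6\varepsilon)\rfloor$.*

### 3.2 Proof of Proposition 3

Set $\sigma=\lfloor c\sqrt{Lg}\rfloor$ and $\lambda=L/(4\sigma)$. By (2), $c\sqrt{Lg}\ge L\ge30$, and
$$\sigma\ge3\varepsilon k+2,\qquad\lambda\le1,\qquad qg\le k\le h/\varepsilon .\tag{3}$$

**Step 1: the instance.** We have $k\cdot64^h\le U^{0.96}\log U<U$. Choose $k$ consecutive blocks of size $64^h$ in $[U-1]$, and identify each with the leaves of Section 2.

For each scale $s\in\{0,\dots,r-1\}$ and block $i\in[k]$, let $X^{s,i}$ be an independent uniform point of block $i$. Write $\mathbf X$ for the whole family, and $\mathbf X^{>s}$ for the points at scales above $s$. Put
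$$z=\sum_{s,i}2^se_{X^{s,i}},\qquad M=3k\,2^r\ge\|z\|_1 .$$

**Step 2: the mask.** Let $A$ be uniform in $\{0,\dots,UM-1\}^U$. Let $\omega$ consist of $A$ and the algorithm's random string. These two are independent of each other and of $\mathbf X$.

For an integer vector $v\ge0$ with $1\le\|v\|_1\le M$, consider the stream that first inserts $A$ and then moves each coordinate monotonically from $A_i$ to $v_i$. Both phases process coordinates in increasing order. This stream is strict, and its length is at most $3U^2M\le n/2$. Let $D_\omega(v,t,\theta)$ be the algorithm's answer after it.

Let $Y$ consist of the random string, the vector $A-z$, and the memory state after $A$ has been inserted. Then:

> (∗) From $Y$ and $v-z$ one can compute $D_\omega(v,t,\theta)$ for all $t,\theta$.

Indeed, the remaining updates are determined by $v-A=(v-z)-(A-z)$. Since $\|z\|_1$ is a constant, $\|v\|_1$ and the number of updates made so far are known as well.

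Each coordinate of $A-z$ takes at most $UM+M$ values, while the entropy of $A-z$ given $\mathbf X$ is $U\log(UM)$. The mutual information therefore satisfies
$$I(\mathbf X;Y)\le S+I(\mathbf X;A-z)\le S+U\log(1+1/U)\le S+2.\tag{4}$$
On the other hand, the chain rule and the independence of the points give
$$I(\mathbf X;Y)\ge\sum_{s,i}I(X^{s,i};Y,\mathbf X^{>s})=\sum_{s,i,j}I_{s,i,j},\tag{5}$$
where $I_{s,i,j}=I\big(X^{s,i}_j;\,Y,\mathbf X^{>s}\mid X^{s,i}_{<j}\big)$.

Fix a scale $s$, a set $G$ of $q$ blocks, and a set $J$ of $g$ levels. We will prove
$$\frac1{qg}\sum_{i\in G,\ j\in J}I_{s,i,j}\ge1.\tag{6}$$
Averaging (6) over $G$ and $J$ and summing over $s$ shows that the sum in (5) is at least $rkh$. With (4), this proves the proposition.

**Step 3: accurate oracles.** Let
$$b=\sum_{s'\le s}\sum_{i=1}^k2^{s'}e_{X^{s',i}}$$
be the part of $z$ at scales up to $s$. Draw independent $J$-probes $(w_i,t^i)$ in the blocks $i\in G$, and put
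$$v=b+2^s\sum_{i\in G}w_i .$$
By (3), $\|v\|_1\le3k2^s$, so $\varepsilon\|v\|_1\le2^s(\sigma-2)$.

The mass $\rho_i$ that $v$ places on blocks before block $i$ is deterministic. For $i\in G$ and $t$ in block $i$,
$$0\le R_v(t)-\rho_i-2^sR_{w_i}(t)<2^{s+1}.$$
Consider the query $(t,\rho_i+2^su)$ at $v$. Its only correct answer is $1$ when $u=R_{w_i}(t)-\sigma$, and its only correct answer is $0$ when $u=R_{w_i}(t)+\sigma$.

Define an oracle for block $i$ by majority vote:
$$f_i^{\omega,b}(w_i,t,u)=\mathbf 1\Big[\Pr\big[D_\omega(v,t,\rho_i+2^su)=1\big]>\tfrac12\Big].$$
The probability is over the probes in the blocks of $G\setminus\{i\}$. In case (a) there are none.

We claim that there is an event $\mathcal E$, depending only on $(\omega,b)$, such that
$$\Pr[\mathcal E]\ge\frac34,\qquad\frac1q\sum_{i\in G}\mathbb E\big[\mathbf 1_{\mathcal E}\,\eta(f_i^{\omega,b})\big]\le2e^{-L}.\tag{7}$$

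In case (a), let $\mathcal E$ be the sure event. A bad probe requires a wrong answer to one of two queries. The stream and both queries are independent of the algorithm's random string, so (7) follows.

In case (b), let $\chi$ indicate that $D_\omega$ answers all queries at $v$ correctly. Put
$$\alpha=\mathbb E[\chi\mid\omega,b],\qquad\alpha_i=\mathbb E[\chi\mid\omega,b,w_i],\qquad\mathcal E=\{\alpha\ge3/4\}.$$
Since $\mathbb E[1-\alpha]\le1/16$, Markov's inequality gives $\Pr[\mathcal E]\ge3/4$.

Condition on $(\omega,b)\in\mathcal E$. The $w_i$ are independent, so the variables $\alpha_i-\alpha$ are projections of $\chi-\alpha$ onto mutually orthogonal subspaces. Bessel's inequality gives
$$\sum_{i\in G}\mathbb E(\alpha_i-\alpha)^2\le\operatorname{Var}\chi\le\tfrac14 .$$
By Chebyshev's inequality, $\sum_{i\in G}\Pr[\alpha_i\le1/2]\le4$. If $\alpha_i>1/2$, both majority votes are correct and $(w_i,t^i)$ is not bad. So the average of $\eta(f_i^{\omega,b})$ over $i\in G$ is at most $4/q\le2e^{-L}$. This proves (7).

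**Step 4: decoding.** Fix $i\in G$ and $j\in J$, and write $X=X^{s,i}$. A decoder is given $Y$, $\mathbf X^{>s}$ and $X_{<j}$. It draws a fresh uniform point $X'$ of block $i$. Let
$$b'=b-2^se_X+2^se_{X'} .$$
The pair $(\omega,b')$ has the same law as $(\omega,b)$, and it is independent of $X$. Hence the oracle $f=f_i^{\omega,b'}$ is independent of $X$.

The decoder can evaluate $(w',t,u)\mapsto f(w'+e_X,t,u)$. This requires only values of $D_\omega$ at vectors
$$b'+2^s\Big(e_X+w'+\sum_{i'\in G\setminus\{i\}}w_{i'}\Big)=b+2^s\Big(e_{X'}+w'+\sum_{i'\in G\setminus\{i\}}w_{i'}\Big).$$
The difference $z-b$ is determined by $\mathbf X^{>s}$. So each of these vectors differs from $z$ by a vector the decoder knows, and (∗) applies.

The decoder runs the procedure of Lemma 2. Let $\pi_{i,j}$ be the probability that its list contains $X_j$. Apply the lemma conditionally on $(\omega,b')$, and use (7). The average of $1-\pi_{i,j}$ over $i\in G$ and $j\in J$ is at most
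$$\frac14+64\left(\frac{2400\,\sigma^2}{Lg}+80\,e^{L/2}e^{-L}\right)\le\frac14+64\big(2400c^2+80e^{-15}\big)<\frac12 .$$

Given $X_{<j}$, the digit $X_j$ has entropy $6$. Given also the list, its entropy is at most $1+2\pi_{i,j}+6(1-\pi_{i,j})$. By data processing, $I_{s,i,j}\ge4\pi_{i,j}-1$. Averaging proves (6), and with it Proposition 3. ∎

### 3.3 The lower bounds of Theorem 1

For part 1, take
$$L=\max\{30,\ \min\{\ln(1/\delta),\ c^2h\}\},\qquad g=\min\{h,\ \lfloor c^2L/(6\varepsilon)^2\rfloor\}.$$
Since $\delta\ge U^{-10}$, we have $L=\Theta(\log(1/\delta))$. A majority vote of $O(1)$ copies has error at most $e^{-L}$. Condition (2) holds with $q=1$, because $U$ is large and $\varepsilon\le c^2/10$. Finally $k=\Theta(\sqrt{Lg}/\varepsilon)=\Theta(K(L))$. Proposition 3(a) gives the claimed bound.

For part 2, note that $K(L_1+L_2)\le2\max\{K(L_1),K(L_2)\}$ and that AllRanks is at least as hard as Rank. Put $L'=\frac14\ln\frac1{\varepsilon^2h}$. If $L'<30$, then $\log_+\frac1{\varepsilon^2\log U}=O(1)$ and part 1 suffices.

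Otherwise take $g=h$ and $L=\min\{L',c^2h\}$. Since $\varepsilon\ge U^{-0.9}$, we have $L=\Theta(L')$. With $q=\lceil2e^L\rceil\le3e^L$,
$$(6q\varepsilon)^2h\le324\,e^{2L}e^{-4L}\le c^2L,$$
so (2) holds. After constant amplification, Proposition 3(b) applies with
$$k=\Theta(\sqrt{Lh}/\varepsilon)=\Omega\Big(K\big(\log_+\tfrac1{\varepsilon^2\log U}\big)\Big).$$
Together with part 1, this proves the lower bound in part 2. ∎

## 4. Matching upper bounds

Store $N$ exactly. Put $p=x/N$, $F(t)=R_x(t)/N$ and $H=\lceil\log U\rceil+1$. We use two standard inequalities.

**Random projections.** Let $\Pi$ have $m$ rows and independent uniform entries $\pm1/\sqrt m$. For fixed vectors $a,a'$ and $u>0$,
$$\Pr\big[|\langle\Pi a,\Pi a'\rangle-\langle a,a'\rangle|>u\|a\|_2\|a'\|_2\big]\le2e^{-c_1m\min(u,u^2)},\tag{8}$$
where $c_1>0$ is absolute. This is Bernstein's inequality for products of subgaussian variables [Ver18, §§2.7–2.8].

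**The DKW inequality** [Mas90]. The empirical distribution function of $k$ independent samples is uniformly within $u$ of the true one, except with probability at most $2e^{-2ku^2}$.

### 4.1 A rank sketch with exponential tails

**Lemma 4.** *Let $L\ge1$, and let $k\ge\max\{L,\sqrt{HL}/\varepsilon\}$ be an integer. A linear sketch of $O(kH)$ words yields an estimate $\widehat F$ with the following property. Conditional on an event of probability at least $1-U^{-20}$, for every $t$ and every $u\ge1$,*
$$\Pr\big[|\widehat F(t)-F(t)|>u\varepsilon\big]\le e^{-uL}.$$

*Proof.* Let $B$ map a vector to its sums over all dyadic intervals. Each column of $B$ has at most $H$ ones. Each prefix is a disjoint union of at most $H$ dyadic intervals, so $F(t)=\langle a_t,Bp\rangle$ for a vector $a_t$ with $\|a_t\|_2^2\le H$.

Let $\mathcal Q$ be the set of averages of $k$ point masses, so $|\mathcal Q|\le U^k$. We use Maurey's sampling argument. The empirical distribution $p'$ of $k$ samples from $p$ satisfies $\mathbb E\|B(p-p')\|_2^2\le H/k$, so some $p'\in\mathcal Q$ attains this bound.

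Store $\Pi_1Bx$ and $\Pi_2Bx$, where $\Pi_1,\Pi_2$ are independent matrices as in (8) with $m=CkH$ rows, and $C$ is a large constant. After scaling by $\sqrt m$, the stored entries are integers of magnitude at most $nH$.

Let $\hat p\in\mathcal Q$ minimize $\|\Pi_1B(p-\hat p)\|_2$. By (8) and a union bound, with probability at least $1-U^{-20}$ the matrix $\Pi_1$ preserves $\|B(p-p')\|_2^2$ within a factor $1\pm\frac12$ for all $p'\in\mathcal Q$. On this event, the residual $\Delta=B(p-\hat p)$ has $\|\Delta\|_2^2\le3H/k$. Output
$$\widehat F(t)=\langle a_t,B\hat p\rangle+\langle\Pi_2a_t,\Pi_2\Delta\rangle .$$
This is computable from the sketch. The residual is independent of $\Pi_2$, and $\|a_t\|_2\|\Delta\|_2\le2H/\sqrt k$. By (8), the error exceeds $u\varepsilon$ with probability at most
$$2\exp\left(-c_1C\min\left\{\frac{u\varepsilon k^{3/2}}2,\ \frac{u^2\varepsilon^2k^2}{4H}\right\}\right)\le2e^{-c_1CuL/4}\le e^{-uL}.\qquad∎$$

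### 4.2 Sampling

The next lemma is a version of the sampler of Jayaram and Woodruff [JW18]. We include a proof that covers all stream lengths.

**Lemma 5.** *There is a linear sketch of $O(H)$ words whose output is within total variation distance $U^{-20}$ of the following experiment: with some probability $\pi=\Omega(1)$ output a sample from $p$, and otherwise report failure.*

*Proof.* Let $d=CH$ for a large constant $C$. For each $i\in[U]$, take an independent unit-rate Poisson process $\Gamma_{i1}<\Gamma_{i2}<\cdots$ and independent standard Gaussian vectors $g_{ij}\in\mathbb R^d$. Put $V_i=\sum_jg_{ij}/\Gamma_{ij}$. This series converges almost surely, and its coordinates are Cauchy variables of a fixed scale.

Store $\sum_ix_iV_i$, which determines $y=\sum_ip_iV_i$. Draw $\tau$ uniformly from $[0.8,0.9]$. If exactly one $i$ satisfies $\cos\angle(y,g_{i1})\ge\tau$, output it. Otherwise report failure.

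The points $\Gamma_{ij}/p_i$ with $p_i>0$ form a unit-rate Poisson process $T_1<T_2<\cdots$. Their labels $i$ are independent samples from $p$. The labels are also independent of the $T_l$ and of the attached Gaussian vectors $g^{(l)}$. We have $y=\sum_lg^{(l)}/T_l$. Hence the event
$$E=\{\cos\angle(y,g^{(1)})\ge\tau\}$$
is independent of the label $i^*$ of $T_1$. Note that $g^{(1)}=g_{i^*1}$.

Condition on the Poisson processes. The coordinates of $(y,g_{i1})$ are then $d$ independent Gaussian pairs. Their correlation is $0$ if $p_i=0$. If $\Gamma_{i1}/p_i=T_l$, it is
$$T_l^{-1}\Big(\sum_{l'}T_{l'}^{-2}\Big)^{-1/2}.$$
This is at most $1/\sqrt2$ for $l\ge2$. For $l=1$ it exceeds $0.95$ with probability bounded below by an absolute constant. Indeed, $\sum_{l\ge2}T_l^{-2}\le\sum_{l\ge2}(T_l-T_1)^{-2}$, and the latter sum is finite and independent of $T_1$.

By Bernstein's inequality, all $U$ cosines are within $0.05$ of these correlations, except with probability $U^{-21}$. So $\Pr[E]=\Omega(1)$. Outside the exceptional event, the algorithm outputs $i^*$ if $E$ holds and fails otherwise.

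It remains to discretize. By the Cauchy law, except with probability $U^{-21}$, all entries of all $V_i$ have magnitude at most $U^{O(1)}$ and $\|y\|_2\ge U^{-O(1)}$. Clip the entries to this range and round them to a sufficiently fine grid of spacing $U^{-O(1)}$. Every cosine then changes by at most $U^{-23}$. Because $\tau$ is random, some test changes with probability $O(U^{-22})$. Each stored coordinate now fits in a word. ∎

Thus $O(k)$ copies, occupying $O(kH)$ words, supply $k$ independent samples from $p$, up to failure probability $e^{-k}+O(kU^{-20})$.

### 4.3 The upper bounds of Theorem 1

Let $L$ be a sufficiently large constant times the argument of $K$ in the relevant part of Theorem 1. Then $L=O(H)$. It suffices to achieve error $O(\varepsilon)$ with $O(K(L)H)$ words, and then rescale $\varepsilon$.

If $\varepsilon^2H\ge L$, draw $\lceil L/\varepsilon^2\rceil=O(K(L))$ samples. By DKW, their empirical distribution solves all four problems.

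Now suppose $\varepsilon^2H<L$. Put $k=\lceil C'\sqrt{HL}/\varepsilon\rceil=O(K(L))$, where $C'$ is a large constant. In particular $k\ge L/\varepsilon$. Maintain the sketch of Lemma 4 and, independently, $k$ samples. Condition on the event of Lemma 4. That event and the samplers add only $e^{-L}+O(U^{-19})$ to the failure probability.

For the analysis, write the samples as $\min\{t:F(t)\ge\xi_j\}$, with $\xi_1,\dots,\xi_k$ independent and uniform in $[0,1]$.

**Rank.** This is Lemma 4 with $u=1$.

**Quantile.** Among the first $\lceil L/\varepsilon\rceil$ samples, say that a value $t$ *qualifies* if $\widehat F(t)\ge\phi-2\varepsilon$. Output the smallest qualifying value $m$.

Except with probability $e^{-L}$, one of these samples has $|\xi_j-\phi|\le\varepsilon$. The first such sample $t$ satisfies $F(t)\ge\phi-\varepsilon$ and $F(t-1)\le\phi+\varepsilon$. It qualifies except with probability $e^{-L}$. In that case $m$ exists and $F(m-1)\le\phi+\varepsilon$.

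For an integer $u\ge1$, consider the support points with
$$F(t)\in[\phi-(u+3)\varepsilon,\ \phi-(u+2)\varepsilon).$$
Apart from the smallest, they have total mass at most $\varepsilon$. So the expected number of them that are sampled is $O(L)$. Each qualifies with probability at most $e^{-uL}$. Summing over $u$ shows that $F(m)\ge\phi-3\varepsilon$, except with probability $O(Le^{-L})$. By the choice of $L$, the total failure probability is at most $\delta$.

**AllRanks.** Let $\Psi$ be the empirical distribution function of the $\xi_j$. Then $F_k=\Psi\circ F$ is the empirical distribution function of the samples. Put $q=\lceil\varepsilon^{-1}\sqrt{L/H}\rceil$, so that
$$kq\ge C'L/\varepsilon^2,\qquad k/q\ge C'H/2.\tag{9}$$
Group the points $t$ by the value of $\lfloor qF_k(t)\rfloor$, and call the smallest point of each group its *anchor*. For $t$ with anchor $t'$, estimate $F(t)$ by
$$\widehat F(t')+F_k(t)-F_k(t').$$
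There are at most $q+1$ anchors, and they are independent of $\widehat F$. So $\widehat F$ has error at most $\varepsilon$ at every anchor, except with probability $(q+1)e^{-L}$.

Divide $[0,1]$ into $q$ equal cells. Apply Chernoff's bound to the number of $\xi_j$ in each cell, and then DKW within the cell. Except with probability $O(qe^{-L})$, the function $\Psi(u)-u$ oscillates by $O(\sqrt{L/(kq)})$ on every cell. By (9) and $L=O(H)$, this is at most $\min\{\varepsilon,1/(2q)\}$ when $C'$ is large. In particular, every cell has empirical mass at least $1/(2q)$.

Since $|F_k(t)-F_k(t')|<1/q$, the interval between $F(t')$ and $F(t)$ contains at most one whole cell. It is therefore covered by three cells, and
$$\big|(F_k(t)-F_k(t'))-(F(t)-F(t'))\big|\le3\varepsilon .$$
So all estimates have error at most $4\varepsilon$.

Finally, $q\le2\sqrt{L/(\varepsilon^2H)}$, and $L$ is a large multiple of $\log\frac1\delta+\log_+\frac1{\varepsilon^2\log U}$. Hence the total failure probability $O(qe^{-L})+O(U^{-19})$ is at most $\delta$. This completes the proof of Theorem 1. ∎

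## References

- **[BKMNS26]** J. Bulánek, R. Kumar, R. Meka, J. Nelson, T. Sarlós. A matrix factorization approach in turnstile streaming. arXiv:2607.28819, 2026.
- **[BL26]** K. Bairaktari, K. G. Larsen. The binary tree mechanism is optimal for differentially private continual counting. arXiv:2607.00876, 2026.
- **[CM05]** G. Cormode, S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. *J. Algorithms* 55, 2005.
- **[DIPW10]** K. Do Ba, P. Indyk, E. Price, D. P. Woodruff. Lower bounds for sparse recovery. SODA 2010.
- **[GKMS02]** A. C. Gilbert, Y. Kotidis, S. Muthukrishnan, M. Strauss. How to summarize the universe: dynamic maintenance of quantiles. VLDB 2002.
- **[GSW24]** M. Gupta, M. Singhal, H. Wu. Optimal quantile estimation: beyond the comparison model. FOCS 2024; arXiv:2404.03847.
- **[JW18]** R. Jayaram, D. P. Woodruff. Perfect $L_p$ sampling in a data stream. FOCS 2018.
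- **[LMW26]** H. Lin, V. Mirrokni, D. P. Woodruff. A near-optimal lower bound for prefix-matrix factorizations. arXiv:2608.08238, 2026.
- **[LNW14]** Y. Li, H. L. Nguyen, D. P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.
- **[LWYC16]** G. Luo, L. Wang, K. Yi, G. Cormode. Quantiles over data streams: experimental comparisons, new analyses, and further improvements. *VLDB Journal* 25, 2016.
- **[Mas90]** P. Massart. The tight constant in the Dvoretzky–Kiefer–Wolfowitz inequality. *Ann. Probab.* 18, 1990.
- **[MSV26]** N. Megow, C. Stein, J. Verschae. Distributionally robust search: the power of information and the limits of moments. arXiv:2611.04559, 2026.
- **[Ver18]** R. Vershynin. *High-Dimensional Probability.* Cambridge University Press, 2018.
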